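\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\BB}{\mathbb B}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\bl}{\mathfrak b}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Det}{det}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}

\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Stable Bernoullicity of Algebraic Actions and Deninger's Problem}
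\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be an arbitrary countably infinite group, and suppose that $f\in M_n(\ZZ(\Gamma))$ has an $\ell^2$ formal inverse. This holds whenever $f\in GL_n(L(\Gamma))$, and for many $f$ which are not invertible. We prove that for every large finite $t$, the product of the algebraic action $X_f$ with the Bernoulli shift of base entropy $t$ is isomorphic to the Bernoulli shift of base entropy $t+\log\Det_{L(\Gamma)}(f)$. In particular, $X_{qf}$ is Bernoulli for all large integers $q$. For sofic groups it follows that the Fuglede-Kadison determinant classifies these actions up to stable isomorphism. For general groups it follows that Deninger's problem can have a negative answer only if some Bernoulli shift of finite base entropy is a proper direct factor of itself. The proof combines a relative isomorphism theorem for fields which can be sampled in a random order with an adaptive quantization of Gaussian fields.
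\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the measure-theoretic structure of algebraic actions of arbitrary countable groups. Let $\Gamma$ be a countably infinite group and $f\in M_n(\ZZ(\Gamma))$. The Pontryagin dual
\[X_f=(\ZZ(\Gamma)^{\oplus n}/\ZZ(\Gamma)^{\oplus n}f)^{\widehat{}}\]
is a compact abelian group, on which $\Gamma$ acts by automorphisms. We always give it the Haar measure. Suppose that $f$ is injective on $\ell^2(\Gamma)^{\oplus n}$, and let $\mu_{|f|}$ be the spectral measure of $|f|$, with total mass $n$. The Fuglede-Kadison determinant is given by
\[\log\Det_{L(\Gamma)}(f)=\int\log\lambda\,d\mu_{|f|}(\lambda).\]
Following the work of Deninger in \cite{Den}, this number was shown to be the entropy of $\Gamma\curvearrowright X_f$ by Li-Thom in \cite{LiThom} for amenable groups, and by Hayes in \cite{HayesFK} for sofic groups. Positivity of the entropy is the content of the following problem (see \cite{DenQ}, Question 26).

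\begin{question}\label{Q:Den}
Suppose $f\in M_n(\ZZ(\Gamma))$ has an inverse over $\ell^1(\Gamma)$, but none over $\ZZ(\Gamma)$. Must $\Det_{L(\Gamma)}(f)>1$?
\end{question}

Chung-Li in \cite{ChungLi} and Kerr-Li in \cite{KerrLi} gave positive answers for amenable and for residually finite groups. In \cite{HayesIT}, Hayes treated all sofic groups, assumed only that $f\in GL_n(L(\Gamma))$, and proved that $X_f$ has completely positive topological entropy. He later isolated a weaker hypothesis. An \emph{$\ell^2$ formal inverse} of $f$ is a $\xi\in M_n(\ell^2(\Gamma))$ with $f\xi=\xi f=1$. It exists exactly when $\int\lambda^{-2}\,d\mu_{|f|}(\lambda)<\infty$. Under this hypothesis $X_f$ is weakly contained in a Bernoulli shift by \cite{HayesWE}, and for sofic $\Gamma$ it has completely positive measure-theoretic entropy by \cite{HayesMM}. Each of these results says that $X_f$ shares a property of Bernoulli shifts, which leads to a second question.

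\begin{question}\label{Q:Bern}
When is $\Gamma\curvearrowright X_f$ isomorphic to the Bernoulli shift of base entropy $\log\Det_{L(\Gamma)}(f)$?
\end{question}

For $\ZZ^d$, completely positive entropy suffices by a theorem of Rudolph-Schmidt in \cite{RS}. For nonamenable groups there is no general Ornstein theory, and a factor of a Bernoulli shift need not be Bernoulli. Hayes showed in \cite{HayesHM} that many principal actions of left-orderable groups are factors of Bernoulli shifts. Lind-Schmidt proved in \cite{LS} that $X_f$ is Bernoulli for $f=M-a-b$, where $M\geq 3$ and $a\neq b$ are sent to $1$ by a homomorphism $\Gamma\to\ZZ$. They asked whether the same is true for all lopsided $f$ over all countable groups. These two papers are the closest earlier work, and both depend on a dominant coefficient of $f$ and on an invariant ordering of its support.

We answer Question \ref{Q:Bern} up to a Bernoulli factor of finite entropy, for every $f$ with an $\ell^2$ formal inverse and with no assumption on the group. Write $B(t)$ for the Bernoulli shift over $\Gamma$ of base entropy $t$. By a theorem of Seward in \cite{SewIso}, it depends only on $t$ up to isomorphism.

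\begin{theorem}\label{T:main}
Let $\Gamma$ be a countably infinite group, and suppose that $f\in M_n(\ZZ(\Gamma))$ has an $\ell^2$ formal inverse. Then for all sufficiently large $t<\infty$ there is an isomorphism of probability measure-preserving actions
\[X_f\times B(t)\cong B\left(t+\log\Det_{L(\Gamma)}(f)\right).\]
\end{theorem}

The theorem applies to all $f\in GL_n(L(\Gamma))$. So it covers all expansive $X_f$, and in particular the lopsided ones. It also applies without a spectral gap. For example, let $\Gamma=\mathbb F_5\times\mathbb F_5$ and $f=12-\sum_s s$, the sum being over the twenty standard generators and inverses. By Kesten's formula for the spectrum of a regular tree, $0$ is in the spectrum of $f$ and $\mu_{|f|}([0,\lambda])=O(\lambda^3)$.

Call two actions $X,Y$ \emph{stably isomorphic} if $X\times B(t)\cong Y\times B(t)$ for some $t<\infty$. It is essential that $t$ be finite, as $t=\infty$ would erase the determinant.

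\begin{cor}\label{C:intro}
Let $\Gamma$ be a countably infinite group, and let $f,g$ be square matrices over $\ZZ(\Gamma)$ with $\ell^2$ formal inverses.

(1): For all large integers $q$, the action $X_{qf}$ is isomorphic to $B(\log\Det_{L(\Gamma)}(qf))$.

(2): If $\Det_{L(\Gamma)}(f)=\Det_{L(\Gamma)}(g)$, then $X_f$ and $X_g$ are stably isomorphic. The converse holds if $\Gamma$ is sofic.

(3): If $f$ is not invertible over $\ZZ(\Gamma)$ and $\Det_{L(\Gamma)}(f)\leq 1$, then $B(t)\cong B(t)\times Y$ for some $t<\infty$ and some action $Y$ which is not a point.
\end{cor}

Part (3) reduces Question \ref{Q:Den}, for an arbitrary group, to a statement about Bernoulli shifts alone. By the recent preprint \cite{OAI}, there is a group with an integral matrix which is invertible over $\QQ(\Gamma)$ and has determinant less than one. Theorem \ref{T:main} applies to this matrix, and shows that taking the product with $X_f$ lowers the base entropy. The same example shows that one cannot take $t=0$ for all groups. We do not decide whether one can take $t=0$ for faithful actions of sofic groups.

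Let us describe the proof. We build one system $Z$ in two ways. The first starts from a Bernoulli shift, the second starts from $X_f$, and each adds finitely many discrete fields one after another. Every added field is a noisy quantization of a field which is conditionally Gaussian. In Section \ref{S:seq} we show that a field which can be sampled stably in a suitable random order is, after stabilization, relatively Bernoulli. Such stability is easy when the Gaussian field has small summable correlations. However, one of our fields is $\xi z$, with $z$ a white noise. Changing a proportion $\varepsilon$ of the past labels can move its conditional means by $\sqrt\varepsilon$, and this can change a proportion $\sqrt\varepsilon$ of the later labels.

To remove this instability we shift the quantization grid according to the past. If the shift follows the conditional mean, then the construction starting from $X_f$ is stable. If the shift ignores the very recent past, then the construction starting from a Bernoulli shift is stable. In Section \ref{S:two} we show that both kinds of shift are dense in one complete metric space, so a generic shift has both properties. The entropies of the added fields are determinants, and they telescope to $\log\Det_{L(\Gamma)}(f)$.

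Several ingredients have earlier sources. Ordering the classes of a hyperfinite subrelation, and coding along them, is an idea from Seward's factor theorem \cite{SewSinai}. The alternating improvement of a joining follows Ornstein theory, in the form given by Burton and Rothstein. Comparing two orders of generating the same variables is the ``bits-back'' argument of \cite{HvC}. Lemma \ref{L:det} is a Szeg\H{o} formula of the kind proved by Arveson in \cite{Arv} and, for random orders, by Austin in \cite{Aus}. We prove the version we need.

\section{Sequential Fields and a Relative Isomorphism Theorem}\label{S:seq}

We begin with conventions. Let $\VV=\Gamma\times\{1,\dots,n\}$, whose elements we call \emph{sites}. If $v=(g,i)$ and $E\subseteq\Gamma$, put $vE=gE\times\{1,\dots,n\}$. A \emph{system} is a measure-preserving action of $\Gamma$ on a standard probability space. All random fields, sets, orders and matrices on $\VV$ are measurable, equivariant functions on some system. We identify factors with invariant $\sigma$-algebras, and write $\Omega\vee X$ for the factor generated by a factor $\Omega$ and a field $X$. Set
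\[\av{\phi}=\sum_{i=1}^n\EE\,\phi_{(e,i)},\qquad d(X,Y)=\av{1_{X\neq Y}},\qquad \|\phi\|_0=\av{\min(1,|\phi|)}.\]
We often use the mass transport principle: the row sums and the column sums of a nonnegative random matrix have the same value under $\av{\cdot}$.

Let $\BB=[0,1]^\Gamma$ with product Lebesgue measure. A countable product of copies of $\BB$ is again a copy of $\BB$. If $Z,Z'$ are extensions of $\Omega$, we write $Z\approx_\Omega Z'$ when there is an isomorphism $Z\times\BB\to Z'\times\BB$ which is the identity on $\Omega\times\BB$.

\begin{definition}
Let $\Omega$ be an essentially free system. A \emph{schedule} on $\Omega$ consists of a field $T$ with values in $[0,1)$ and, for each $m\geq0$, a partition of $\VV$ into linearly ordered sets of size $2^m$, called \emph{$m$-blocks}. We require that $T$ is constant on blocks, and that each $(m+1)$-block is a concatenation of two $m$-blocks. The \emph{$m$-stage} of $v$ is $\lfloor 2^mT_v\rfloor$. Write $w\prec_m v$ if $w$ has a smaller $m$-stage than $v$, or precedes $v$ in its $m$-block. These partial orders increase with $m$, and we denote their union by $\prec$. The schedule is \emph{total} if $\prec$ is a total order.
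\end{definition}

The pair (stage, position in the block) takes $4^m$ values and increases lexicographically along $\prec_m$. So a recursion along $\prec_m$ has finitely many steps. We use the subscript $\prec v$ for restriction to $\{w:w\prec v\}$.

\begin{definition}
Let $\cA$ be countable, and $\mathcal P\subseteq\Prob(\cA)$ be closed in $\ell^1$. A \emph{sampler} consists of a random \emph{seed} $U$ and a measurable map $\pi$ so that $\pi(U,p)$ has law $p$ for each $p\in\mathcal P$, and $p\mapsto\pi(U,p)$ is continuous in probability. A \emph{rule of level $m$} is a measurable equivariant assignment $p_v(\omega,x)\in\mathcal P$, for $\omega\in\Omega$ and $x\in\cA^\VV$, which involves only those $x_w$ with $w\prec_m v$. Given i.i.d.\ seeds $U_v$ independent of $\Omega$, the \emph{output} of the rule is the unique field satisfying $X_v=\pi(U_v,p_v(\omega,X))$.
\end{definition}

\begin{definition}
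A field $X$ is \emph{sequential} over $\Omega$ if, on some extension, there are seeds $U$ and rules $p^k$ with outputs $X^k$ so that the Shannon entropies $H(p^k_v)$ are uniformly bounded and
\[X^k_v\to X_v,\qquad p^k_v(X^k)\to p_v,\qquad H(p^k_v(X^k))\to H(p_v)\]
in probability, where $p_v$ is a function of $\omega$ and $X_{\prec v}$. We write $X=X(U)$, and set $h(X|\Omega)=\av{H(p)}$.
\end{definition}

In this situation $X_v=\pi(U_v,p_v)$, and $p_v$ is a function of $\omega$ and $U_{\prec v}$. Thus $p_v$ is the conditional law of $X_v$ given $\omega$ and either $U_{\prec v}$ or $X_{\prec v}$.

\begin{lemma}\label{L:basic}
(a): Let $\phi$ be an integrable field which is a function of $(\omega,U)$. Its averages over $m$-blocks converge in $L^1$ to a field on $\Omega$. This limit is the same for $\phi$ and $\EE(\phi|\Omega)$.

(b): Let $X$ be sequential. Given $\omega$ and $X$, the seeds are independent, and $U_v$ has the law of a seed conditioned on $\pi(U_v,p_v)=X_v$.
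\end{lemma}

\begin{proof}
(a): The averages of $\EE(\phi|\Omega)$ form a reverse martingale. For $\phi-\EE(\phi|\Omega)$, we may assume by approximation that $\phi_v$ is bounded and involves only the seeds in $vE$, with $E$ finite. The averages then have variance $O(2^{-m})$.

(b): For the output of a rule this is clear by recursion. For bounded $\psi$, the function $(p,a)\mapsto\EE(\psi(U)\,|\,\pi(U,p)=a)$ is bounded, and is continuous wherever $p(a)>0$. So the identities expressing (b) pass to the limit.
\end{proof}

The \emph{profile} of $X$ is the limit $h$ of the block averages of $H(p)$. By (a), it is also the limit of the block averages of $-\log p_v(X_v)$. Define $h^k$ in the same way from $p^k$, so that $h^k\to h$ in $L^1$. We call $X$ \emph{tame} if the rules can be chosen with $h^k\leq h$.

\begin{theorem}\label{T:iso}
Fix a schedule on $\Omega$. If $X,Y$ are tame sequential fields with the same profile, then $\Omega\vee X\approx_\Omega\Omega\vee Y$.
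\end{theorem}

We will join $X$ and $Y$ by coupling their seeds $U$ and $U'$. A \emph{block coupling of level $m$} is obtained by generating the $m$-stages in order, equivariantly, as follows. Given $\omega$ and the earlier stages of $(U,U')$, the pairs $(U_\bl,U'_\bl)$ are independent over the $m$-blocks $\bl$ of the current stage, and each of $U_\bl,U'_\bl$ is a family of i.i.d.\ seeds. A block coupling of level $m$ is also one of every higher level.

\begin{lemma}\label{L:step}
Let $X,Y$ be as in Theorem \ref{T:iso}. Let $\lambda$ be the law of $(\omega,X,Y)$ under some block coupling, and let $\varepsilon>0$. Then there is a block coupling $(U^+,U')$ over $\Omega\times\BB$, and a field $X^*$, with the following properties.

(1): $X^*$ is a function of $(\omega,\beta)\in\Omega\times\BB$ and of $Y(U')$.

(2): $(\omega,X^*,Y(U'))$ has law $\lambda$.

(3): $d(X(U^+),X^*)<\varepsilon$.
\end{lemma}

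\begin{proof}
Choose one of the rules $r=p^k$ whose output $X^r$ satisfies $d(X^r,X)<\varepsilon/3$. Let $m$ be a common level for $r$ and the given coupling. Let $q_v$ be the conditional laws of $Y$. Take $l\geq m$, and let $\bl$ denote an $l$-block.

\emph{Step 1: Construction of $X^*$.} Let $U'$ be independent of $(\omega,\beta)$, and $Y=Y(U')$. Use $\beta$ to supply independent uniform variables $\beta_{\bl,y}$, one for each $\bl$ and each possible word $y$ on $\bl$. The variables $\beta_{\bl,Y_\bl}$ are i.i.d.\ and independent of $(\omega,U')$, and we use them for the random choices on $\bl$. First draw seeds $\widetilde U'_v$ conditioned on $\pi(\widetilde U'_v,q_v)=Y_v$. Then draw $\widetilde U$, one $m$-stage at a time, from the conditional laws of the given coupling. By Lemma \ref{L:basic} (b), we have $Y=Y(\widetilde U')$, and $(\omega,\widetilde U,\widetilde U')$ is distributed as the given coupling. So $X^*=X(\widetilde U)$ satisfies (1) and (2). Put $\widetilde X=X^r(\widetilde U)$.

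\emph{Step 2: Conditioning on $\beta$ has little effect on $\widetilde X$.} Condition on $\omega$, on the $U'_w$ with $w\prec\bl$, and on the $\beta_{\bl',y}$ with $\bl'\prec\bl$. Then $\widetilde X_\bl=\Phi(Y_\bl,\beta_{\bl,Y_\bl})$ for a fixed map $\Phi$. The conditional laws $\mu_\bl,\nu_\bl$ of $Y_\bl,\widetilde X_\bl$ satisfy
\[\mu_\bl(Y_\bl)=\prod_{v\in\bl}q_v(Y_v),\qquad \nu_\bl(\widetilde X_\bl)=\prod_{v\in\bl}r_v(\widetilde X)(\widetilde X_v).\]
Here $\nu_\bl$ is the law prescribed by $r$ given the earlier $m$-stages of $\widetilde X$. It is a product measure over the $m$-blocks in $\bl$. If we also condition on $\beta$, the law of $\widetilde X_\bl$ becomes
\[\nu^\beta_\bl(x)=\sum_y\mu_\bl(y)1_{\Phi(y,\beta_{\bl,y})=x}.\]
Average over the $\beta_{\bl,y}$ with $y\ne Y_\bl$. Jensen's inequality bounds the relative entropy by
\[\EE\KL(\nu^\beta_\bl\|\nu_\bl)\leq\EE\log\left(1+\frac{\mu_\bl(Y_\bl)}{\nu_\bl(\widetilde X_\bl)}\right)\leq\log2+\EE\left(\log\mu_\bl(Y_\bl)-\log\nu_\bl(\widetilde X_\bl)\right)^+.\]
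Let $\bl$ be the block of a fixed site. After division by $2^l$, the right side converges to $\EE(h^k-h)^+=0$, by Lemma \ref{L:basic} (a).

Let $\bar d$ be the transportation distance for the normalized Hamming metric. Marton's inequality \cite{Mar} says that $\bar d(\nu',\nu)\leq(\KL(\nu'\|\nu)/2M)^{1/2}$ if $\nu$ is a product of $M$ factors. Taking the $m$-blocks as factors, we find that $\EE\,\bar d(\nu_\bl^\beta,\nu_\bl)\to0$ as $l\to\infty$.

\emph{Step 3: Construction of $U^+$.} The word $\widetilde X_\bl$ is a function of $\omega,\beta,U'_\bl$ and the $U'_w$ with $w\prec\bl$. By martingale convergence there are $l'\geq l$ and a field $\widehat X$ so that $\PP(\widehat X_\bl\neq\widetilde X_\bl)<1/l$, and $\widehat X_\bl$ involves only $\omega,\beta,U'_\bl$ and the $U'_w$ with $w\prec_{l'}\bl$. Let $\widehat\nu_\bl$ be its law when only $U'_\bl$ is random. Then $\EE\,\bar d(\widehat\nu_\bl,\nu_\bl)\to0$.

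We treat the $l$-blocks recursively along $\prec_{l'}$, using fresh randomness. Let $\nu^+_\bl$ be the law prescribed by $r$ given the earlier $m$-stages of the field $X^+$ being built. Draw $X^+_\bl$ given $\widehat X_\bl$ from an optimal coupling of $\nu^+_\bl$ and $\widehat\nu_\bl$. Then draw seeds $U^+_\bl$ conditioned to produce $X^+_\bl$. Given the preceding blocks, both $U^+_\bl$ and $U'_\bl$ are i.i.d.\ seeds. So $(U^+,U')$ is a block coupling of level $l'$, and $X^+=X^r(U^+)$.

The contribution of the $j$th $m$-stage to $d(X^+,\widetilde X)$ is at most $o(1)$ plus the mean of $\bar d(\nu_\bl,\nu^+_\bl)$ over that stage. On each $m$-block, these two laws are values of one measurable function, which does not depend on $l$. It is evaluated at the earlier stages of $(\omega,\widetilde X)$ and $(\omega,X^+)$, and both of these have the law of $(\omega,X^r)$. Approximate this function by one involving finitely many sites. Induction on $j$ then gives $d(X^+,\widetilde X)\to0$, and (3) holds for large $l$.
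\end{proof}

\begin{proof}[Proof of Theorem \ref{T:iso}]
Start with independent seeds. Apply Lemma \ref{L:step} repeatedly, exchanging the roles of $X$ and $Y$ each time, with summable errors $\varepsilon_k$ and new variables $\beta_k$. By (2) we may glue the resulting joinings. We obtain fields $(X_k,Y_k)$ on one system, with $d(X_k,X_{k-1})+d(Y_k,Y_{k-1})<\varepsilon_k$. Let $(X_\infty,Y_\infty)$ be their limit. Then $(\omega,X_\infty)$ has the law of $(\omega,X)$ and is independent of $(\beta_k)_k$. The same is true of $Y_\infty$.

For odd $k$, properties (1) and (3) show that $X_k$ is within $2\varepsilon_k$ of a field whose value at $v$ is a function of $\omega,\beta_1,\dots,\beta_k$ and finitely many coordinates of $Y_k$. Choose the later errors so small that this remains true for $(X_\infty,Y_\infty)$, with error $3\varepsilon_k$. Do the same for even $k$. Then $X_\infty$ and $Y_\infty$ determine each other given $\omega$ and $(\beta_k)_k$.
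\end{proof}

\begin{cor}\label{C:seq}
Let $\Omega$ be essentially free and ergodic, and let $X$ be sequential over $\Omega$. Then for all large $c<\infty$,
\[(\Omega\vee X)\times B(c)\approx_\Omega\Omega\times B(c+h(X|\Omega)).\]
\end{cor}

\begin{proof}
Choose an integer $M\geq2$ with $\log M\geq\sup H(p^k_v)$. Adjoin to $X$ an independent i.i.d.\ field, uniform on $\{1,\dots,M\}$. In the $k$th rule, sample the new coordinate from the mixture of the uniform law and a point mass which has entropy $\log M-(h^k-h)^+$. These rules show that the enlarged field is tame, with profile $h+\log M$. Let $Y$ be a field on a finite alphabet whose coordinates are independent given $\Omega$, with entropies $h_v+\log M$. Theorem \ref{T:iso} gives $(\Omega\vee X)\times B(n\log M)\approx_\Omega\Omega\vee Y$.

The field $Y$ is tame for every schedule. Consider the ergodic equivalence relation on $\Omega\times\{1,\dots,n\}$ whose classes are the copies of $\VV$. By theorems of Dye it has an ergodic hyperfinite subrelation, and this is isomorphic to tail equivalence on $\{0,1\}^{\mathbb N}$ (see \cite{Kec}, Section 3). We obtain a schedule with $T=0$ for which every profile is constant. Apply Theorem \ref{T:iso} to $Y$ and an i.i.d.\ field, with this schedule. This proves the claim for $c=n\log M$, and hence for all larger $c$.
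\end{proof}

\section{Gaussian Fields in a Random Order}\label{S:gauss}

We will need a quantization which keeps Gaussian fields exactly Gaussian. It comes from a partition of unity. Let $\varphi_\tau$ be the centered normal density of variance $\tau$.

\begin{lemma}\label{L:mix}
There are a countable probability vector $(\lambda_j)_{j\in J}$ of finite entropy, $c_j\in[-1,1]$ with $\sum_j\lambda_jc_j=0$, and $\tau_j\in[1,2]$ so that
\[\sum_{j\in J}\sum_{k\in\ZZ}\lambda_j\varphi_{\tau_j}(x-c_j-k)=1\quad\mbox{for all $x\in\RR$}.\]
\end{lemma}

\begin{proof}
Starting with $g_0=1$, we construct $1$-periodic functions with $4^{-i}\leq g_i\leq3\cdot4^{-i}$ and Lipschitz constant at most $C^i4^{-i}$. Put $\sigma_i=cC^{-i}$ and $N_i=\lceil 1/(c\sigma_i)\rceil$, and let
\[G_i(x)=\frac1{N_i}\sum_{k\in\ZZ}\left(g_i(k/N_i)-2\cdot4^{-i-1}\right)\varphi_{\sigma_i^2}(x-k/N_i),\qquad g_{i+1}=g_i-G_i.\]
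Comparing sums with integrals gives $|G_i-g_i+2\cdot4^{-i-1}|=O(c4^{-i})$ and $|G_i'|=O(4^{-i}/\sigma_i)$, with absolute constants. So the induction continues if $c$ is small and $C$ is then chosen large.

We have $\sum_iG_i=1$. Each $G_i$ is a positive combination of $N_i=e^{O(i+1)}$ periodized Gaussians, of total mass at most $3\cdot4^{-i}$. Thus the weights sum to one and have finite entropy. Finally, convolve with $\varphi_1$, and subtract from the centers their mean.
\end{proof}

From now on $\cA=J\times\ZZ$. For $a=(j,k)$ set $r(a)=c_j+k$ and $\tau(a)=\tau_j$. For $u\in\RR$ and $V\geq0$, define a probability vector on $\cA$ by
\[P_{u,V}(a)=\lambda_j\varphi_{V+\tau(a)}(u-r(a)).\]
If $\zeta$ is normal with mean $u$ and variance $V$, then $\EE P_{\zeta,0}=P_{u,V}$. We use the standard exponential clock sampler. Its seed is a family $(U^a)_{a\in\cA}$ of independent exponential variables, and $\pi(U,p)$ is the $a$ which minimizes $U^a/p(a)$.

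\begin{lemma}\label{L:couple}
Fix $V_0$. The entropy $H(P_{u,V})$ is bounded and uniformly continuous on $\RR\times[0,V_0]$. There is a $C$, depending only on $V_0$, with the following property. If $V,V'\leq V_0$ and
\[a=\pi(U,P_{u,V}),\quad a'=\pi(U,P_{u',V'}),\quad \rho=r(a)-u,\quad\rho'=r(a')-u',\]
then $\EE\rho^2\leq C$ and
\[\EE\left(|\rho-\rho'|+1_{a\neq a'}(1+|\rho|)\right)\leq C\left(\min(1,|u-u'|)+|V-V'|\right).\]
\end{lemma}

\begin{proof}
The number $P_{u,V}(a)$ and its first derivatives are bounded by $C\lambda_je^{-(r(a)-u)^2/C}$. This gives the moment bound. It also gives the claim on entropy, by dominated convergence and periodicity in $u$. The last inequality follows from the moment bound when $|u-u'|\geq1$. For any $p,p'$ and $x\in\cA$, a direct computation gives
\[\PP(\pi(U,p)=\pi(U,p')=x)=\left(\sum_{y}\max\left(\frac{p(y)}{p(x)},\frac{p'(y)}{p'(x)}\right)\right)^{-1}\geq\frac{\min(p(x),p'(x))}{1+\|p-p'\|_1}.\]
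Hence $\PP(\pi(U,p)=x\neq\pi(U,p'))\leq|p(x)-p'(x)|+p(x)\|p-p'\|_1$. When $|u-u'|\leq1$, sum this against $1+|r(x)-u|$, and do the same with $p,p'$ exchanged. Since $|\rho-\rho'|=|u-u'|$ if $a=a'$, the inequality follows.
\end{proof}

\begin{definition}
A real field $\zeta$ is \emph{Gaussian over $\Omega$} if, given $\Omega$, it is Gaussian with mean $\mu$ and covariance $\Sigma=LL^*$, where $\av{\mu^2}<\infty$, the $\Sigma_{vv}$ are bounded by a constant $V_0$, and $L$ is a matrix on $\Omega$ whose rows and columns are square summable.
\end{definition}

We do not assume that $\Sigma$ is a bounded operator. If it is, one can take $L=\Sigma^{1/2}$. Given $\tau\in[1,2]^\VV$, equip $\ell^2(\VV)\oplus\ell^2(\VV)$ with the norm
\[\|(h,\alpha)\|_\tau^2=\|h\|_2^2+\sum_w\tau_w\alpha_w^2.\]
Let $L_v$ be the $v$th row of $L$. For $S\subseteq\VV$, let $K_S$ be the closed span of the $(L_w,\delta_w)$ with $w\in S$. It does not depend on $\tau$. Let $\Sigma^S=\Sigma^{S,\tau}$ be the Gram matrix of the projections of the vectors $(L_v,0)$ to $K_S^\perp$. This is the covariance of $\zeta$ after observing the $\zeta_w$, $w\in S$, with independent Gaussian errors of variances $\tau_w$.

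Suppose $\prec$ is a total order defined on $\Omega$. Let $V_v=V_v(\tau)=\Sigma^{\prec v}_{vv}$, and let $I_v$ be the projection of $(L_v,\delta_v)$ to $K_{\prec v}^\perp$. The $I_v$ are orthogonal, and $\|I_v\|_\tau^2=V_v+\tau_v$. We write the second component of $I_v$ as $\delta_v-\sum_{w\prec v}\alpha_{vw}(\tau)\delta_w$.

\begin{lemma}\label{L:hilb}
(a): The orthogonal projection onto $K_S$ is strongly continuous in $\tau\in[1,2]^\VV$, for the product topology.

(b): We have $\sum_v\alpha_{vw}(\tau)^2\leq V_0+2$, and
\[|V_v(\tau)-V_v(\tau')|\leq\sum_w\left(\alpha_{vw}(\tau)^2+\alpha_{vw}(\tau')^2\right)|\tau_w-\tau'_w|.\]

(c): If $S$ is an equivariant random set, then $K_S$ consists of all $(h,\alpha)\in K_\VV$ with $\alpha$ supported in $S$.

(d): If $\tau$ is a field on any extension of $\Omega$, then almost surely the $I_v$ span $K_\VV$. Consequently
\[\Sigma_{vv}-V_v=\sum_{w\prec v}\frac{(\Sigma^{\prec w}_{vw})^2}{V_w+\tau_w}.\]
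\end{lemma}

\begin{proof}
(a): Let $Q$ be the projection for $\tau=1$, and $G=1\oplus\tau$. The projection for $\tau$ is $(QG|_{K_S})^{-1}QG$, and $G$ is strongly continuous in $\tau$ with $1\leq G\leq2$.

(b): The first claim is Bessel's inequality for the vector $(0,\delta_w)$ and the orthogonal family $(I_v)_v$. Next, $V_v(\tau)$ is the minimum of $\|\cdot\|_\tau^2$ on $(L_v,0)+K_{\prec v}$. Evaluating each of the two norms at the minimizer of the other proves the second claim.

(c): We use the von Neumann dimension of an equivariant random subspace, which is the value of $\av{\cdot}$ on the diagonal of its projection. It is faithful, and by polar decomposition it is preserved by bounded equivariant injections with dense range. Every $(h,\alpha)\in K_\VV$ satisfies $h_u=\sum_w\alpha_wL_{wu}$, because the columns of $L$ are square summable. So $(h,\alpha)\mapsto\alpha$ is injective on $K_\VV$. It maps both of the spaces in (c) onto dense subspaces of $\ell^2(S)$. They are therefore nested spaces of the same dimension $\av{1_S}$, and so they are equal.

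(d): The closed span of the $I_v$ is an equivariant copy of $\ell^2(\VV)$. It thus has dimension $n$, as does $K_\VV$. Since $I_w\perp K_{\prec v}$ for $w\succeq v$, the $I_w$ with $w\prec v$ span $K_{\prec v}$. The formula is Parseval's identity.
\end{proof}

Bounded equivariant random operators on $\ell^2(\VV)$ have the trace $\tr(A)=\av{A_{vv}}$. For $A$ positive and injective, we write $\Lambda(A)=\frac12\tr\log A$. This is half the logarithm of the Fuglede-Kadison determinant. We regard $\tau$ as a diagonal operator.

\begin{lemma}\label{L:det}
Let $\tau$ be a field with values in $[1,2]$ on an extension of $\Omega$.

(a): If $\Sigma$ is bounded, then $\frac12\av{\log(1+V/\tau)}=\Lambda(1+\tau^{-1/2}\Sigma\tau^{-1/2})$.

(b): Suppose $GL=LG=1$, where $G$ is bounded and has finitely supported rows and columns. Set $A=G^*G$. Then $\Sigma^\VV=(A+\tau^{-1})^{-1}$, and $\frac12\av{\log(1+V/\tau)}=\Lambda(A+\tau^{-1})-\Lambda(A)$.
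\end{lemma}

\begin{proof}
For $0<\theta\leq1$, make the above definitions with $\tau/\theta$ in place of $\tau$, and set
\[\Psi(\theta)=\av{\log(\theta\|I_v\|^2/\tau_v)}=\av{\log(1+\theta V_v(\tau/\theta)/\tau_v)}.\]
Then $\Psi(0+)=0$. Let $e_v,n_w$ be the unit vectors along $I_v$ and $(0,\delta_w)$. Since $I_v$ minimizes the norm on a fixed affine space,
\[\frac{d}{d\theta}\log\|I_v\|^2=-\frac1\theta\sum_w(e_v,n_w)^2.\]
By mass transport and Lemma \ref{L:hilb} (d), we get $\Psi'(\theta)=\theta^{-1}\av{\operatorname{dist}(n_w,K_\VV)^2}$. The vectors $(0,\delta_w)$ and $(L_w,0)$ have the same distance to $K_\VV$. Therefore
\[\Psi'(\theta)=\tr(\Sigma^{\VV,\tau/\theta}\tau^{-1}).\]
In case (a) this is $\tr(M(1+\theta M)^{-1})$ with $M=\tau^{-1/2}\Sigma\tau^{-1/2}$, and we integrate. In case (b),
\[K_\VV^\perp=\{(Gx,-\theta\tau^{-1}x):x\in\ell^2(\VV)\}.\]
Such a vector has squared norm $((A+\theta\tau^{-1})x,x)$, and its inner product with $(L_w,0)$ is $x_w$. So $\Sigma^{\VV,\tau/\theta}=(A+\theta\tau^{-1})^{-1}$, and $\Psi'(\theta)=2\frac d{d\theta}\Lambda(A+\theta\tau^{-1})$. Lastly, $\Lambda(A+\theta\tau^{-1})\to\Lambda(A)$ as $\theta\to0$, because $A\leq A+\theta\tau^{-1}\leq A+\theta$.
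\end{proof}

We now choose a schedule in which distinct blocks at nearly equal times barely interact. Put $\epsilon_m=2^{-4^m}$.

\begin{lemma}\label{L:schedule}
Let $\Omega$ be essentially free, and $\zeta$ Gaussian over $\Omega$. Let $E_m\ni e$ be finite symmetric sets increasing to $\Gamma$. Then $\Omega$ has a total schedule with the following property. For each $m$, the interval $[0,1)$ is divided into a well-ordered family of intervals, which refines the dyadic partition of level $m$. Their preimages under $T$, called $m$-layers, satisfy:

(S1): if $v,w$ lie in one $m$-layer and in different $m$-blocks, then $v\notin wE_m$;

(S2): for all $w$ and all $\tau\in[1,2]^\VV$, the sum of $\alpha_{vw}(\tau)^2$ over such $v$ is at most $\epsilon_m$.
\end{lemma}

\begin{proof}
Call $\av{1_S}/n$ the density of a random set $S$. For each $m$ we construct the $m$-blocks, and a countable well-ordered partition of $\VV$ into cells. Each cell will be a union of $m$-blocks, of density in $(0,2^{-m}]$. Each partition will refine the previous one, respecting the order.

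The $0$-blocks are singletons. For $m\geq1$, form the $m$-blocks by pairing the $(m-1)$-blocks within each old cell. This is possible since an aperiodic countable Borel equivalence relation has a Borel subrelation with classes of size two (see \cite{KM}, Proposition 7.4). We then subdivide the old cells by transfinite recursion, starting from the single cell $\VV$ when $m=0$.

Let $S$ be the union of the new cells chosen so far, and let $Z_0$ be what remains of the first old cell not yet exhausted. Let $w$ lie in a block $\bl\subseteq Z_0$. As the finite set $E$ increases to $\Gamma$, the spaces $K_{S\cup\bl\cup(wE)^c}$ decrease to $K_{S\cup\bl}$. Indeed, from a vector in their intersection we may subtract an element of $K_\bl$ and then apply Lemma \ref{L:hilb} (c). So the squared norm of the projection of $(0,\delta_w)$ to
\begin{equation}\label{E:gap}
K_{S\cup\bl\cup(wE)^c}\ominus K_{S\cup\bl}
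\end{equation}
decreases to zero. By Lemma \ref{L:hilb} (a) and Dini's theorem, it does so uniformly in $\tau$.

Choose a symmetric $E\supseteq E_m$ so that, for a family of blocks in $Z_0$ of positive density, this squared norm is at most $\epsilon_m/(V_0+2)$ for all $\tau$ and all sites of the block. A locally finite Borel graph has a countable Borel coloring. So some subfamily, of density in $(0,2^{-m}]$, has $v\notin wE$ whenever $v,w$ lie in different blocks. Its union is the next cell. The recursion ends at a countable ordinal.

Let $T_v$ be the limit, as $m\to\infty$, of the total density of the cells preceding that of $v$. It is uniformly distributed and constant on blocks, and the cells are preimages of intervals. Cut these intervals at the dyadic points of level $m$ to get the layers. Then (S1) holds, and it implies that the schedule is total. If $v\succ w$ is in the cell of $w$ but in another block, then $I_v$ lies in the space (\ref{E:gap}). Bessel's inequality now gives (S2).
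\end{proof}

The layers give us a substitute for Gronwall's inequality.

\begin{lemma}\label{L:gron}
Take a schedule as above, and $C,m$ with $(1+C)^{2^m}\epsilon_m<1$. Let $\Delta^k\geq0$ be fields bounded in $L^2$. Let $D^k$ be random matrices supported on $\{(v,w):w\prec v\}$, with entries in $[0,C]$ and uniformly bounded column sums. Assume that for each $w$, the sum of $D^k_{vw}$ over the $v$ in the $m$-layer of $w$ and outside its $m$-block is at most $C\epsilon_m$. Assume also that for each random set $Z$ defined on $\Omega$,
\[\av{1_Z\Delta^k}\leq\av{1_ZD^k\Delta^k}+o(1).\]
Then $\av{\Delta^k}\to0$.
\end{lemma}

\begin{proof}
We show by transfinite induction that the mean of $\Delta^k$ over each layer tends to zero. By the $L^2$ bound, this property passes to countable unions of layers. Fix a layer, and suppose it holds for all earlier ones. Let $Z_p$ be the set of sites in this layer which are in position $p$ of their block. Put $x_p=\limsup_k\av{1_{Z_p}\Delta^k}$ and $x=\sum_px_p$. Mass transport gives
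\[x_p\leq C\sum_{p'<p}x_{p'}+C\epsilon_mx.\]
Hence $x\leq(1+C)^{2^m}\epsilon_mx$, and so $x=0$.
\end{proof}

\section{Quantizations Adapted to Two Factors}\label{S:two}

Let $\zeta$ be Gaussian over $\Omega$, and fix a total schedule with layers satisfying (S1). Let $F^i_v$ be the set of sites which can be reached from $v$ by one or more steps $w\to w'$ with $w'\prec_iw$ and $w'\in wE_i$. These \emph{windows} satisfy $F_v^i\subseteq vE_i^{4^i}$, and $w\in F^i_v$ implies $F^i_w\subseteq F^i_v$. They increase to $\{w:w\prec v\}$. Put $V^i_v=\Sigma^{F^i_v}_{vv}$. By Lemma \ref{L:hilb} (a) and Dini's theorem,
\begin{equation}\label{E:dini}
\av{\sup\nolimits_\tau\left(V^i(\tau)-V(\tau)\right)}\to0.
\end{equation}
A \emph{local function of level $i$} is a measurable equivariant assignment $s_v(\omega,b)\in\RR$, for $b\in\cA^\VV$, which involves only $b|_{F^i_v}$.

Fix i.i.d.\ seeds $W$, independent of $\Omega$ and $\zeta$. A local function $s$ determines a field $b$ by the recursion
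\begin{equation}\label{E:quant}
b_v=\pi(W_v,P_{\zeta_v-s_v,0}),\qquad s_v=s_v(\omega,b).
\end{equation}
We call the pair of fields $(b,s)$ a \emph{local quantization}. Write $R_v=s_v+r(b_v)$ and $\tau_v=\tau(b_v)$. Suppose a finite set $S$ contains the windows of all its sites. As a function of $\zeta$, the likelihood of $b_S$ is then proportional to $\prod_{w\in S}\varphi_{\tau_w}(\zeta_w-R_w)$. So given $\Omega$ and $b_S$, the field $\zeta$ is Gaussian with covariance $\Sigma^{S,\tau}$, and its mean is the usual linear regression on $R_S$. Call $S$ a \emph{past} if it is $\VV$ or is of the form $\{w:w\prec v\}$. By martingale convergence, the conditional law is Gaussian with covariance $\Sigma^{S,\tau}$ for pasts as well.

\begin{definition}
A pair $(b,s)$ is a \emph{quantization of $\zeta$ over $\Omega$} if $s_v$ is a function of $\omega$ and $b_{\prec v}$, and there are local quantizations $(b^k,s^k)$ converging to $(b,s)$ in probability so that
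\[\EE(\zeta_w|\Omega,b^k_S)\to\EE(\zeta_w|\Omega,b_S)\quad\mbox{in $L^2$, for all sites $w$ and all pasts $S$}.\]
\end{definition}

Equation (\ref{E:quant}) passes to such limits. By taking characteristic functions, so does the statement that $\zeta$ is Gaussian with covariance $\Sigma^{S,\tau}$ given $\Omega$ and $b_S$. Put
\[M_v=\EE(\zeta_v|\Omega,b_{\prec v}),\qquad u_v=M_v-s_v.\]
Then the law of $b_v$ given $\Omega$ and $b_{\prec v}$ is $P_{u_v,V_v}$. Observing $b_v$ divides the conditional variance of $\zeta_v$ by $1+V_v/\tau_v$. Computing the conditional mutual information of $b_v$ and $\zeta_v$ in two ways, we get
\begin{equation}\label{E:entropy}
\av{H(P_{u,V})}=\av{-\log P_{\zeta-s,0}(b)}+\tfrac12\av{\log(1+V/\tau)}.
\end{equation}

To compare $b$ with the outputs of rules, adjoin seeds $U_v$ conditioned on $\pi(U_v,P_{u_v,V_v})=b_v$. We draw them independently of each other and of $\zeta$, given $\Omega$ and $b$. Then $U_v$ is a seed independent of $(\Omega,b_{\prec v},U_{\prec v})$. As the order is total, $U$ is i.i.d.\ and independent of $\Omega$. We say that $b$ is \emph{$\eta$-approximable} if some rule of the form $P_{u',V'}$, with $V'\leq V_0$, has an output $b'$ for these seeds with
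\[d(b,b')+\|u-u'(b')\|_0+\|V-V'(b')\|_0<\eta.\]
Suppose this holds for all $\eta>0$. By Lemma \ref{L:couple}, the field $b$ is then sequential, and $h(b|\Omega)$ is given by (\ref{E:entropy}). We have two criteria for approximability.

\begin{proposition}\label{P:one}
Suppose the schedule satisfies (S2). For each local function $\widehat u$ and $\eta>0$, there is a $\theta_1(\widehat u,\eta)>0$ so that every quantization with $\|u-\widehat u(b)\|_0<\theta_1(\widehat u,\eta)$ is $\eta$-approximable.
\end{proposition}

\begin{proof}
Let $\widehat u$ have level $i$. Take any sequence of quantizations with $\|u-\widehat u(b)\|_0\to0$. For the $k$th one, let $b'$ be the output of the rule $u'=\widehat u(b')$, $V'=V^k(\tau')$, where $\tau'=\tau(b')$. Let $\Delta=1_{b\ne b'}$. By Lemma \ref{L:couple}, Lemma \ref{L:hilb} (b) and (\ref{E:dini}), the inequality in Lemma \ref{L:gron} holds with
\[D_{vw}=C\left(1_{w\in F^i_v}+\alpha_{vw}(\tau)^2+\alpha_{vw}(\tau')^2\right).\]
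For $m\geq i$, a site of $F^i_v$ in the $m$-layer of $v$ is in the $m$-block of $v$. Together with (S2) and Lemma \ref{L:hilb} (b), this verifies the other hypotheses of Lemma \ref{L:gron} for large $m$. So $d(b,b')\to0$. It follows that $u-u'$ and $V-V'$ tend to zero in probability.
\end{proof}

We say that $\zeta$ is \emph{weakly correlated} over $\Omega$ if $|\Sigma_{vw}|\leq\kappa_{vw}$ for $v\neq w$, where $\kappa\geq0$ is a deterministic, symmetric, $\Gamma$-invariant matrix with row sums at most $1/4$. Then $\overline\kappa=\sum_{k\geq1}\kappa^k$ has row sums at most $1/3$. In this case we always take the sets $E_m$ so large that $\sum_{v\notin wE_m}\overline\kappa_{vw}\leq\epsilon_m$.

\begin{proposition}\label{P:two}
Suppose $\zeta$ is weakly correlated. For each local function $\widehat s$ and $\eta>0$, there is a $\theta_2(\widehat s,\eta)\in(0,\eta)$ so that every quantization with $\|s-\widehat s(b)\|_0<\theta_2(\widehat s,\eta)$ is $\eta$-approximable. In particular, the quantization with $s=0$ is sequential.
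\end{proposition}

\begin{proof}
For $S\subseteq\VV$ let
\[x^S=\left((\Sigma+\tau)|_{S\times S}\right)^{-1}(R-\mu)|_S.\]
Expand the inverse in a Neumann series about the diagonal. Its entries are bounded by those of $1+\overline\kappa$. Also $\EE(|R_v-\mu_v|^2\,|\,\Omega)\leq C$, by Lemma \ref{L:couple}. So the regression formula
\[\EE(\zeta|\Omega,b_S)=\mu+\Sigma x^S\]
passes from finite sets to pasts, and from local quantizations to all quantizations. In particular $|\alpha_{vw}|\leq\overline\kappa_{vw}$, and
\begin{equation}\label{E:resid}
\tau_wx^{\prec v}_w=\EE(R_w-\zeta_w\,|\,\Omega,b_{\prec v})\quad\mbox{for $w\prec v$}.
\end{equation}

Let $\widehat s$ have level $i$, and take a sequence of quantizations with $\|s-\widehat s(b)\|_0\to0$. For the $k$th one, $k\geq i$, use the following rule. Put $s'=\widehat s(b')$, $R'=s'+r(b')$, $\tau'=\tau(b')$ and $F=F^k_v$. Define $x'^F$ from $R',\tau'$ as above, and set
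\[M'_v=\mu_v+(\Sigma x'^F)_v,\qquad u'=M'-s',\qquad V'=V^k(\tau').\]
We have $|M'-\mu|\leq\overline\kappa|R'-\mu|$ and $\|R'-M'\|_{L^2}\leq C$. So $\|M'-\mu\|_{L^2}$ is finite by recursion, and is then bounded independently of $k$. Hence the fields
\[\Delta_v=|R_v-R'_v|+1_{b_v\neq b'_v}(1+|R_v-\zeta_v|)\]
are bounded in $L^2$.

Given the labels and seeds up to and including $v$, the mean of $|R_v-\zeta_v|$ is at most $|r(b_v)-u_v|+\sqrt{V_0}$. Since $R=M+r(b)-u$, Lemma \ref{L:couple} gives
\begin{equation}\label{E:delta}
\EE(\Delta_v|\Omega)\leq C\,\EE\Big(|M_v-M'_v|+|V_v-V'_v|+\sum_{w\in F^i_v}\Delta_w\,\Big|\,\Omega\Big)+o(1).
\end{equation}
Here and below $o(1)$ is meant in $L^1$. On $F$ we have the identity
\[(\Sigma+\tau')(x^F-x'^F)=R-R'+(\tau'-\tau)x^F.\]
Therefore
\[|M_v-M'_v|\leq\sum_{w\prec v}\overline\kappa_{vw}\left(|R_w-R'_w|+1_{b_w\neq b'_w}|x^{\prec v}_w|\right)+o(1).\]
The error comes from replacing $x^F$ by $x^{\prec v}$. It involves only the paths in the Neumann series which leave $F$, so it tends to zero uniformly over quantizations.

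The event $b_w\ne b'_w$ is determined by $\Omega,b_{\prec v},U_{\prec v}$, and (\ref{E:resid}) is unchanged if we also condition on $U_{\prec v}$. Thus
\[\EE(|M_v-M'_v|\,|\,\Omega)\leq\sum_{w\prec v}\overline\kappa_{vw}\EE(\Delta_w|\Omega)+o(1).\]
By Lemma \ref{L:hilb} (b) and (\ref{E:dini}), the same bound holds for $|V_v-V'_v|$. Insert these in (\ref{E:delta}). By (S1), Lemma \ref{L:gron} applies with $D_{vw}=C(\overline\kappa_{vw}1_{w\prec v}+1_{w\in F_v^i})$. We conclude that $\av\Delta\to0$, and hence that $u-u'$ and $V-V'$ tend to zero in probability.
\end{proof}

The first criterion asks that $M-s$ be nearly local, and the second that $s$ be nearly local. The main point of the paper is that one shift can do both.

\begin{theorem}\label{T:two}
Let $\Omega_1\subseteq\Omega_2$ be essentially free systems. Suppose that $\zeta$ is Gaussian with mean zero over $\Omega_1$, and is Gaussian and weakly correlated over $\Omega_2$. Let $W$ be independent of $\Omega_2$ and $\zeta$. Then there are a schedule on $\Omega_1$ and a pair $(b,s)$, which is a function of $\Omega_1,\zeta,W$, so that over each of $\Omega_1,\Omega_2$ the pair $(b,s)$ is a quantization and $b$ is sequential.
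\end{theorem}

\begin{proof}
Apply Lemma \ref{L:schedule} over $\Omega_1$, with the sets $E_m$ required by weak correlation over $\Omega_2$. Local functions and the symbols $\Sigma,V,M,u$ refer to $\Omega_1$, unless we say otherwise. Let $\mathcal C$ be the closure of the set of local quantizations in the complete metric $d(b,b')+\|s-s'\|_0$. We make two claims.

\emph{Claim 1:} There is a dense $G_\delta$ subset of $\mathcal C$, containing the local quantizations, at whose points all the maps $(b,s)\mapsto\EE(\zeta_w|\Omega_l,b_S)\in L^2$ are continuous. Here $l=1,2$, $w$ is a site and $S$ is a past.

\emph{Claim 2:} Every nonempty open set $O\subseteq\mathcal C$ admits a local function $\widehat u$ so that $\|u-\widehat u(b)\|_0$ has infimum zero over the local quantizations in $O$.

Grant these for the moment, and fix $\eta>0$. By the two claims, the union over $\widehat u$ of the sets $\{\|u-\widehat u(b)\|_0<\theta_1(\widehat u,\eta)\}$ has dense interior. Let $\theta_2$ be as in Proposition \ref{P:two} over $\Omega_2$. The union over $\widehat s$ of the sets $\{\|s-\widehat s(b)\|_0<\theta_2(\widehat s,\eta)\}$ is open, and contains all local quantizations. By the Baire category theorem, some $(b,s)$ lies in both unions for all rational $\eta$, and in the set from Claim 1. Since $\theta_2<\eta$, each $s_v$ is a function of $\Omega_1$ and $b_{\prec v}$. So $(b,s)$ is a quantization over both factors, and the theorem follows from Propositions \ref{P:one} and \ref{P:two}.

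To prove Claim 1, fix $l,w,S$, and let $\Sigma^{S,\tau}$ refer to $\Omega_l$. Consider
\[\Theta(b,s)=\inf_g\EE|\zeta_w-g(\omega,b)|^2-\EE\,\Sigma^{S,\tau(b)}_{ww},\]
where $g$ runs over the bounded functions of $\Omega_l$ and finitely many coordinates of $b_S$. For fixed $g$ the expression is continuous on $\mathcal C$, by Lemma \ref{L:hilb} (a). It is nonnegative at local quantizations, and so it is nonnegative everywhere. Thus $\Theta\geq0$ is upper semicontinuous, and its zero set is a $G_\delta$ containing the local quantizations.

Suppose $\Theta(b,s)=0$, and choose $g$ for which the expression is less than $\varepsilon$. It remains less than $\varepsilon$ at nearby $(b',s')$. Since $\Theta\geq0$, the Pythagorean theorem shows that $g(\omega,b')$ is within $\sqrt\varepsilon$ of $\EE(\zeta_w|\Omega_l,b'_S)$. This proves continuity at $(b,s)$. There are countably many choices of $l,w,S$, so Claim 1 follows.

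We turn to Claim 2. For a local quantization and $w\prec v$, observing $b_w$ changes the conditional mean of $\zeta_v$ by
\[G_{vw}(r(b_w)-u_w),\qquad\mbox{where }G_{vw}=\frac{\Sigma^{\prec w}_{vw}}{V_w+\tau_w}.\]
These are martingale increments. So they are orthogonal, and the second moment of each is the expected decrease of the conditional variance. Hence
\begin{equation}\label{E:innov}
\Big\langle\Big|M_v-\sum_{w\in F^i_v}G_{vw}(r(b_w)-u_w)\Big|^2\Big\rangle=\Big\langle\Sigma_{vv}-V_v-\sum_{w\in F^i_v}\frac{(\Sigma^{\prec w}_{vw})^2}{V_w+\tau_w}\Big\rangle.
\end{equation}
The right side depends only on the joint law of $(\omega,\tau)$. The invariant laws on $\Omega_1\times[1,2]^\VV$ with the given first marginal form a compact space. By Lemma \ref{L:hilb} (a), the right side is a continuous function on this space, and by Lemma \ref{L:hilb} (d) it decreases to zero. By Dini's theorem, (\ref{E:innov}) tends to zero uniformly over all local quantizations.

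Now choose a local function $s^0$ whose quantization lies in $O$. By Lemma \ref{L:couple} and recursion at the level of $s^0$, there is a $\delta>0$ so that every local quantization with $\|s-s^0(b)\|_0<\delta$ lies in $O$. Fix $i$ so large that the difference on the left of (\ref{E:innov}) always has $\|\cdot\|_0$ less than $\delta/4$. Put $G^k_{vw}=\Sigma^{F^k_w}_{vw}/(V^k_w+\tau_w)$. We have
\[|\Sigma^{F^k_w}_{vw}-\Sigma^{\prec w}_{vw}|^2\leq V_0(V^k_w-V_w),\]
and $r(b)-u$ is uniformly bounded in $L^2$. So by (\ref{E:dini}) there is a $k\geq i$, at least the level of $s^0$, for which
\begin{equation}\label{E:local}
\Big\|M_v-\sum_{w\in F^i_v}G^k_{vw}(r(b_w)-u_w)\Big\|_0<\delta/2
\end{equation}
for all local quantizations. Define a local function of level $k$ by the recursion
\[\widehat u_v=\sum_{w\in F^i_v}G^k_{vw}(r(b_w)-\widehat u_w)-s^0_v.\]
The $G^k_{vw}$ and the sizes of the windows $F^i_v$ are bounded, and $s=M-u$. So (\ref{E:local}) shows that $\|s-s^0(b)\|_0<\delta$ as soon as $\|u-\widehat u(b)\|_0$ is small enough.

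It remains to make $\|u-\widehat u(b)\|_0$ small. For $k'\geq k$, define a local function $s$ of level $k'$ recursively: let $s_v+\widehat u_v$ be the linear regression of $\zeta_v$ on the values $R_w=s_w+r(b_w)$, $w\in F^{k'}_v$, with error variances $\tau_w$. For the resulting quantization, this regression is $\EE(\zeta_v|\Omega_1,b_{F^{k'}_v})$. Therefore
\[\av{|u-\widehat u(b)|^2}=\av{V^{k'}-V},\]
which tends to zero by (\ref{E:dini}). This proves Claim 2.
\end{proof}

\section{Stable Bernoullicity and Deninger's Problem For Arbitrary Groups}

We regard $f\in M_n(\ZZ(\Gamma))$ as the $\Gamma$-invariant matrix on $\VV$ whose $((g,i),(gh,j))$ entry is the coefficient of $h$ in $f_{ij}$. Then, with $\TT=\RR/\ZZ$,
\[X_f=\{x\in\TT^\VV:fx=0\},\qquad\log\Det_{L(\Gamma)}(f)=\Lambda(f^*f).\]
The formal inverse $\xi$ may be taken real, and is a matrix with square summable rows and columns. Its existence shows that $f$ and $f^*$ are injective on $\ell^2(\VV)$, and that $\Lambda(f^*f)>-\infty$. By duality, $f$ maps $\TT^\VV$ onto itself, and so preserves Haar measure. If $z$ is an i.i.d.\ field of mean zero and finite variance, then $\xi z$ converges in $L^2$ at each site, and $f\xi z=z$.

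\begin{proof}[Proof of Theorem \ref{T:main}]
Let $|f|$ denote the entrywise absolute value of $f$ in this proof. Fix an integer $N$ so large that
\[\kappa=2N^{-2}|f||f|^*+2\sum_{k\geq1}\left(2N^{-2}|f|^*|f|\right)^k\]
has row sums at most $1/4$. This matrix will witness weak correlation each time we claim it. We include an independent copy of $\BB$ in all the systems below, so that they are essentially free. They are factors of Bernoulli shifts, and so they are ergodic.

\emph{Step 1: Two factors.} Let $a$ be an i.i.d.\ field on $J\times\{0,\dots,N-1\}$, with probabilities $\lambda_j/N$. Set $\tau=\tau(a)$ and $\Omega_0=\BB\vee a$. Given $\Omega_0$, let the $Y_v$ be independent and normal, with means $r(a_v)$ and variances $\tau_v$. By Lemma \ref{L:mix}, the field $y=Y/N\bmod1$ has the Haar measure on $\TT^\VV$.

Over $\Omega_0$ the field $fY/N$ is Gaussian, with covariance $N^{-2}f\tau f^*$, and it is weakly correlated. Let $a'$ be its quantization with shift zero. By Proposition \ref{P:two}, $a'$ is sequential over $\Omega_0$. Write $a'_v=(j_v,k_v)$, and put
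\[\tau'=\tau(a'),\qquad c_v=c_{j_v},\qquad z=fY/N-c-k,\qquad A=N^{-2}f^*(\tau')^{-1}f.\]
The conditional law of $(j,z)$ given $(a,Y)$ depends only on $fy$, which is Haar distributed. It follows that the pairs $(j_v,z_v)$ are i.i.d., with law $\lambda_j\varphi_{\tau_j}(z)\,dz$. It also follows that, given $(j,z)$, the point $y$ is uniformly distributed on the coset $\{y:fy=z+c\bmod 1\}$. Define
\[g=Y/N-\xi(z+c),\qquad x=g\bmod1.\]
Then $fg=k$. The point $x$ has the Haar measure on $X_f$, and is independent of $(j,z)$.

We claim that $g$ is a function of $a'$. The field $g'=g-\EE(g|a')$ is square integrable and centered, and $fg'=0$. Let $\phi$ be a bounded centered function of finitely many of the underlying i.i.d.\ variables. The translates of $\phi$ form a Bessel sequence, so $v\mapsto\EE(\phi g'_v)$ is in $\ell^2(\VV)$. This vector is killed by $f$, and hence is zero. Thus $g'=0$, as claimed. We therefore have factors
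\[\Omega_1=\BB\vee x\vee j\ \subseteq\ \Omega_2=\BB\vee a\vee a',\qquad\Omega_1\cong\BB\times X_f\times B(nH(\lambda)).\]

\emph{Step 2: A common extension.} Let
\[\zeta=N\xi z=Y-N(g+\xi c).\]
Over $\Omega_1$ this is Gaussian with mean zero and $L=N\xi(\tau')^{1/2}$. So Lemma \ref{L:det} (b) applies to it, with the operator $A$ above. Over $\Omega_2$ it is a translate of $Y$. Apply Bayes' formula to finitely many coordinates of $a'$, and pass to the limit. We see that $\zeta$ is Gaussian over $\Omega_2$, with covariance
\[(\tau^{-1}+A)^{-1}=\sum_{l\geq0}(-\tau A)^l\tau.\]
So it is weakly correlated over $\Omega_2$. Let $(b,s)$ be given by Theorem \ref{T:two}, and set
\[\tau''=\tau(b),\qquad\Omega_3=\Omega_1\vee b,\qquad Z=\Omega_2\vee b.\]

\emph{Step 3: The extension $Z$ of $\Omega_3$.} Let $\widetilde x\in[0,1)^\VV$ be the lift of $x$, and put
\[\widetilde Y=\zeta+N(\widetilde x+\xi c)=Y+N(\widetilde x-g).\]
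By Lemma \ref{L:det} (b), $\widetilde Y$ is Gaussian over $\Omega_3$ with covariance $(A+(\tau'')^{-1})^{-1}$. So it too is weakly correlated. Obtain $\widetilde a_v$ from $a_v$ by adding $N(\widetilde x-g)_v\in N\ZZ$ to the second coordinate. Then $\tau(\widetilde a)=\tau$ and $\widetilde Y-r(\widetilde a)=Y-r(a)$.

Given $y$, the pair $(a,Y)$ is independent of $(\BB,j,z,W)$, and hence of $(\Omega_3,\widetilde Y)$. Its coordinates are then independent. At each site, a pair $(a_v,Y_v)$ with $Y_v\equiv Ny_v\bmod N$ has conditional probability $P_{Y_v,0}(a_v)$. So given $\Omega_3$ and $\widetilde Y$, the $\widetilde a_v$ are independent with laws $P_{\widetilde Y_v,0}$. That is, $\widetilde a$ is distributed as the quantization of $\widetilde Y$ with shift zero. By Proposition \ref{P:two} it is sequential over $\Omega_3$.

The field $\widetilde a$ is a function of $a$ and $a'$. Conversely, $\widetilde a$ and $x$ determine $a$ and $g$, and hence $k=fg$. So $\Omega_3\vee\widetilde a=Z$.

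\emph{Step 4: The entropies.} Apply Corollary \ref{C:seq} to the two towers
\[\Omega_0\subseteq\Omega_2\subseteq Z,\qquad\Omega_1\subseteq\Omega_3\subseteq Z.\]
For all large $t'$ we obtain
\begin{equation}\label{E:towers}
\BB\times B(t'+h_0)\approx_\BB Z\times B(t')\approx_\BB\BB\times X_f\times B(t'+h_1),
\end{equation}
where
\begin{align*}
h_0&=nH(\lambda)+n\log N+h(a'|\Omega_0)+h(b|\Omega_2),\\
h_1&=nH(\lambda)+h(b|\Omega_1)+h(\widetilde a|\Omega_3).
\end{align*}
We evaluate these by (\ref{E:entropy}) and Lemma \ref{L:det}. The first term of (\ref{E:entropy}) has the same value $\gamma$ for $a'$ and $\widetilde a$, because in both cases the index in $J$ and the residual have joint law $\lambda_j\varphi_{\tau_j}(z)\,dz$. For $b$ it has the same value $\gamma'$ over $\Omega_1$ and $\Omega_2$. Using $\Lambda(1+GG^*)=\Lambda(1+G^*G)$ and multiplicativity of the determinant, we find
\begin{align*}
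h(a'|\Omega_0)&=\gamma+\Lambda(\tau)+\Lambda(A+\tau^{-1}),\\
h(b|\Omega_2)&=\gamma'+\Lambda(A+\tau^{-1}+(\tau'')^{-1})-\Lambda(A+\tau^{-1}),\\
h(b|\Omega_1)&=\gamma'+\Lambda(A+(\tau'')^{-1})-\Lambda(A),\\
h(\widetilde a|\Omega_3)&=\gamma+\Lambda(A+\tau^{-1}+(\tau'')^{-1})-\Lambda(A+(\tau'')^{-1}).
\end{align*}
Also $\Lambda(A)=\Lambda(f^*f)-n\log N-\Lambda(\tau')$, and $\Lambda(\tau')=\Lambda(\tau)$. Hence
\[h_0-h_1=n\log N+\Lambda(\tau)+\Lambda(A)=\log\Det_{L(\Gamma)}(f).\]

\emph{Step 5: Removing $\BB$.} Put $t=t'+h_1$. By (\ref{E:towers}), there is a measurable, equivariant family of measure space isomorphisms
\[\Phi_\beta\colon X_f\times B(t)\to B\left(t+\log\Det_{L(\Gamma)}(f)\right),\qquad\beta\in\BB.\]
Suppose first that $\Gamma$ is nonamenable. Bowen proved in \cite{BowFRI} that every nontrivial Bernoulli shift over $\Gamma$ factors onto every Bernoulli shift over $\Gamma$. Let $\psi\colon B(1)\to\BB$ be a factor map. Then $(p,\omega)\mapsto(\Phi_{\psi(\omega)}(p),\omega)$ is an isomorphism of actions
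\[X_f\times B(t+1)\cong B\left(t+1+\log\Det_{L(\Gamma)}(f)\right).\]
Now suppose that $\Gamma$ is amenable. The action $X_f\times B(t)$ is an essentially free factor of a Bernoulli shift, so it is Bernoulli by \cite{OW}. Its entropy is $t+\log\Det_{L(\Gamma)}(f)$, as one sees by taking entropies relative to the copies of $\BB$ in (\ref{E:towers}). This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:intro}]
(1): Multiplication by $q$ maps $X_{qf}$ onto $X_f$, with kernel $(\frac1q\ZZ/\ZZ)^\VV$. The map $x\mapsto\widetilde x/q$ is an equivariant Borel section. So $X_{qf}\cong X_f\times B(n\log q)$, and Theorem \ref{T:main} applies when $q$ is large.

(2): The first statement is immediate from Theorem \ref{T:main}. The converse follows from it as well, since base entropy is an isomorphism invariant of Bernoulli shifts over sofic groups by \cite{Bow}.

(3): Let $h=\log\Det_{L(\Gamma)}(f)\leq0$. For large $t$, Theorem \ref{T:main} gives
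\[B(t+h)\cong B(t+h)\times\left(B(-h)\times X_f\right).\]
If $X_f$ were a point, then $f$ would have a left inverse in $M_n(\ZZ(\Gamma))$. This left inverse would equal $\xi$, and so $f$ would be in $GL_n(\ZZ(\Gamma))$. Thus $Y=B(-h)\times X_f$ is not a point.
\end{proof}

Our proof adjoins the field $b$ to $X_f$ before any recoding takes place, and this is the main reason that $t$ must be large. It remains to be decided whether, for sofic $\Gamma$ and faithful $X_f$, the factor $B(t)$ can be cancelled from Theorem \ref{T:main}.

\end{document}
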